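# The size of a random section of a symmetric convex body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal constants, the radius of a random section of an arbitrary origin-symmetric convex body. The formula holds in every position and every codimension, with no change of dimension between the upper and lower bounds, and the radius may be measured in any seminorm. We also determine the mean width of the section, obtain the optimal comparison between random and best sections, and give a closed formula for all $\ell_p$-ellipsoids.

## 1. Introduction

A *body* is an origin-symmetric convex body $K\subset\mathbb R^N$. Write $\|\cdot\|$ for its norm and $h_K$ for its support function. Let $|\cdot|$ and $B$ be the Euclidean norm and ball, and let $G$ be a standard Gaussian vector. For a seminorm $\phi$ put
$$R_\phi(K)=\max_K\phi,\qquad R(K)=\max_{x\in K}|x|,\qquad w(K)=\mathbb Eh_K(G).$$
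Throughout, $0\le n<N$, and $E$ is a Haar-distributed subspace of codimension $n$. The letters $c,C$ denote positive universal constants.

We study $R(K\cap E)$ and, more generally, $R_\phi(K\cap E)$. Up to a factor 2, the latter is the optimal worst-case error in $\phi$ for recovering $x\in K$ from $n$ Gaussian measurements.

### Previous results

Milman's form of Dvoretzky's theorem [M1] gives $R(K\cap E)\asymp\sqrt N/\mathbb E\|G\|$ when $\dim E$ is small. Klartag and Vershynin [KV] extended its range. In higher dimensions the low $M^*$-estimate [M2, PT, G] gives an upper bound.

Giannopoulos and Milman [GM], and later with Tsolomitis [GMT], sought a general two-sided formula. Their bounds match after changing the dimension of the section, or under extra assumptions on $K$. Recently Mourtada [Mou, Corollary 1.9] obtained a two-sided characterization for all bodies up to constant factors in $\dim E$, which is suitable when $\dim E\le cN$. Such losses matter, because changing the dimension by one can change the radius by an arbitrary factor.

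Small codimensions were studied for ellipsoids in [HKNPU] and for $\ell_p$-ellipsoids in [HPS]. Guédon, Litvak, Tatarko and Vritsiou [GLTV] proved a general upper bound and two lower bounds, which match in many examples. They leave open the order of the radius even for an ellipsoid with two distinct axis lengths, where their bounds differ by $\sqrt n$.

### New results

For $t>0$ define
$$H_t(y)=H_t^K(y)=\max_x\big\{2\langle x,y\rangle-|x|^2-t^2\|x\|^2\big\}=\max_{x\ne0}\frac{\langle x,y\rangle^2}{|x|^2+t^2\|x\|^2}.$$
The first maximum is attained at the proximal point
$$X_t(y)=\operatorname*{argmin}_x\big\{|y-x|^2+t^2\|x\|^2\big\}.$$
Put
$$d(t)=d_K(t)=\mathbb EH_t(G),\qquad v(t)=v_K(t)=t^2\,\mathbb E\|X_t(G)\|^2.$$
The function $d$ decreases continuously and strictly from $N$ to $0$. For an ellipsoid with semi-axes $\sigma_i$, it is the effective dimension $\sum\sigma_i^2/(\sigma_i^2+t^2)$ of ridge regression. Define $t_n$, $v_n$ and $X$ by
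$$d(t_n)=n+\tfrac12,\qquad v_n=v(t_n),\qquad X=X_{t_n}(G).$$
For a random variable $Z$ and a number $\rho$, write $Z\simeq\rho$ if
$$\mathbb P\big(\rho/(Cu)\le Z\le Cu\rho\big)\ge1-u^{-c(1+v_n)}\qquad\text{for all }u\ge1.$$

**Theorem 1.** For every body $K$, every $0\le n<N$ and every seminorm $\phi$,
$$R_\phi(K\cap E)\simeq R_\phi(K\cap t_nB)+\left(\frac{\mathbb E\phi(X)^2}{\mathbb E\|X\|^2}\right)^{1/2}.\tag{1}$$
In particular,
$$R(K\cap E)\simeq\min\left\{R(K),\ \sqrt{\frac{n+1}{\mathbb E\|X\|^2}}\right\}.\tag{2}$$
Moreover,
$$w(K\cap E)\simeq\sqrt{n+1}\;t_n.\tag{3}$$

Since $\phi$ is arbitrary, a linear change of variables extends (1) to Gaussian measurements with any nondegenerate covariance. Symmetry cannot be dropped. For $K=[0,1]^2+\varepsilon B$ and $n=1$, the radius is at least $1$ with probability at least $1/2$, and is $O(\varepsilon)$ with probability at least $1/4$.

One bounded section of codimension $j$ forces random sections of larger codimension to be bounded [LT, GMT, V, LPT]. The known loss is $C\sqrt{N/n}$ for $n\ge Cj$, and grows like $(N/n)^{n/(2(n-j))}$ for general $n>j$ [LPT]. In [GLTV, Corollary 1.4] it is $\sqrt{nN}/(n+1-j)$ times a projection norm, which can be arbitrarily large. We obtain the optimal loss.

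**Theorem 2.** If $F$ is a subspace of codimension $j\le n$, then for all $u\ge1$,
$$\mathbb P\left(R(K\cap E)>4u\,\frac{\sqrt{(n+1)(N-j)}}{n+1-j}\,R(K\cap F)\right)\le u^{-(n+1-j)/2}.$$
For all $1\le j\le n<N$, the factor is optimal up to a universal constant.

Finally, the formula can be evaluated. Let $\mathcal E_p=\operatorname{diag}(\sigma_1,\dots,\sigma_N)B_p^N$ with all $\sigma_i>0$. For $1<p<\infty$ and $z>0$, let $\alpha_p(z)\in(0,1)$ solve $\alpha^{p-1}/(1-\alpha)=z^p$. With $g$ standard normal, put $\alpha_1(z)=\mathbb P(|g|>1/z)$ and $\alpha_\infty(z)=\mathbb P(|g|<z)$.

**Theorem 3.** Let $1\le p\le\infty$. Choose $\kappa$ so that the numbers $a_i=\alpha_p(\sigma_i/\kappa)$ sum to $n+\frac12$, and put $S=\sum a_i(1-a_i)$. Then, with constants depending only on $p$, we have $v_n\asymp S$ and
$$R(\mathcal E_p\cap E)\simeq\min\big\{R(\mathcal E_p),\ \sqrt{n+1}\,\kappa\,S^{-1/p}\big\}.$$

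Gordon's escape theorem [G] has an uncertainty of order $\sqrt n$ in the codimension. We remove it by an exact identity for random hyperplane sections (Section 3), combined with the even Poincaré inequality of [CFM] (Section 4). The lower bounds then follow from the upper bound by duality.

## 2. The effective dimension

We recall standard facts about proximal maps [Mor]. The function $H_t$ is even, convex and $C^1$, with $\nabla H_t=2X_t$, and
$$H_t^K(y)+H_{1/t}^{K^\circ}(y)=|y|^2,\qquad\text{so}\qquad d_K(t)+d_{K^\circ}(1/t)=N.\tag{4}$$
The map $X_t$ is odd and 1-Lipschitz. Its derivative $A$ exists almost everywhere, is symmetric, and satisfies $0\preceq A\preceq I$. The Gaussian Poincaré inequality and integration by parts therefore give
$$\mathbb E\langle\theta,X_t(G)\rangle^2\le\mathbb E\langle A\theta,\theta\rangle=\mathbb E\langle\theta,G\rangle\langle\theta,X_t(G)\rangle\le|\theta|^2.\tag{5}$$

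The optimality conditions for $X_t=X_t(y)$ are $h_K(y-X_t)=t^2\|X_t\|$ and $\langle y-X_t,X_t\rangle=t^2\|X_t\|^2$. They imply
$$H_t(y)=\langle y,X_t\rangle=|X_t|^2+t^2\|X_t\|^2\tag{6}$$
and, for every $x$,
$$\begin{aligned}2\langle x,y\rangle-|x|^2&\le|X_t|^2-|x-X_t|^2+2t^2\|x\|\,\|X_t\|\\&\le H_t(y)-|x-X_t|^2+t^2\|x\|^2.\end{aligned}\tag{7}$$
Bound $H_{\lambda t}$ from below by testing $x=X_t$, and from above by the first line of (7). This gives, for all $\lambda>0$,
$$(1-\lambda^2)\,v(t)\le d(\lambda t)-d(t)\le(\lambda^{-2}-1)\,v(t).\tag{8}$$

**Lemma 4 (interlacing).** For every subspace $F$, we have $d_K(t)\le d_{K\cap F}(t)+\operatorname{codim}F$, where $d_{K\cap F}$ is computed in $F$.

*Proof.* By induction and rotation, assume $F=e_1^\perp$. For $\lambda\ge1$ let $D=\operatorname{diag}(\lambda,1,\dots,1)$. Then
$$H_t^{DK}(y)=\max_x\big\{2\langle Dx,y\rangle-|Dx|^2-t^2\|x\|^2\big\}.$$
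The maximizer $x$ is unique, and $Y=Dx$ is the proximal point for $DK$. By the envelope theorem,
$$\partial_\lambda H_t^{DK}(y)=\tfrac2\lambda(y_1Y_1-Y_1^2).$$
This is at most $4|y|^2$ in absolute value, and its Gaussian mean is nonnegative by (5). Thus $d_{DK}(t)$ is nondecreasing in $\lambda$.

As $\lambda\to\infty$, $\|x\|_{DK}\to\|P_Fx\|$ locally uniformly. Hence $H_t^{DK}(y)\to y_1^2+H_t^{K\cap F}(P_Fy)$. Dominated convergence finishes the proof. ∎

## 3. Escape through a mesh without loss of dimension

**Lemma 5.** Let $L\subset\mathbb R^N$, $N\ge2$, be a nonempty compact symmetric convex set. Let $s\ge0$ satisfy $sR(L)^2<1$. If $G,G'$ are independent standard Gaussian vectors, then
$$\mathbb E\exp\Big(\frac s2h_{L\cap G'^\perp}(G)^2\Big)=\mathbb E\Big[\sqrt{1-s|\nabla h_L(G)|^2}\,\exp\Big(\frac s2h_L(G)^2\Big)\Big].$$

*Proof.* First suppose that $h_L$ is positive and $C^2$ away from the origin. Consider the random planar body
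$$P=\{(\langle x,G\rangle,\langle x,G'\rangle):x\in L\}.$$
Its law is rotation invariant. Its support function is $h(\theta)=h_L(G\cos\theta+G'\sin\theta)$, and its radial function $\rho$ satisfies $\rho(0)=h_{L\cap G'^\perp}(G)$.

The boundary point with normal angle $\theta$ has polar angle $\alpha=\theta+\beta$, where $\beta=\arctan(h'/h)$. Its squared length is $h^2+h'^2=h^2/\cos^2\beta$. Set
$$U(h,\beta)=\int_0^\beta e^{sh^2/(2\cos^2b)}\,db.$$
The substitution $z=h\tan b$ gives $\partial_hU=s\int_0^{h'}e^{s(h^2+z^2)/2}dz$. Since $d\alpha=d\theta+d\beta$ and $\oint dU=0$, we obtain
$$\int_0^{2\pi}e^{s\rho^2/2}d\alpha=\int_0^{2\pi}e^{sh^2/2}\Big[e^{sh'^2/2}-sh'\int_0^{h'}e^{sz^2/2}dz\Big]d\theta.$$

Take expectations. All terms are integrable because $sR(L)^2<1$, and by rotation invariance both integrands may be evaluated at angle $0$. Given $G$, the variable $h'(0)=\langle G',\nabla h_L(G)\rangle$ is centered normal with variance $\sigma^2=|\nabla h_L(G)|^2$. By Gaussian integration by parts, the bracket has conditional mean
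$$(1-s\sigma^2)\,\mathbb E\big[e^{sh'(0)^2/2}\mid G\big]=\sqrt{1-s\sigma^2}.$$
This proves the smooth case.

In general, take smooth bodies $L_i\supset L$ converging to $L$. Their sections converge to those of $L$, and $\nabla h_{L_i}\to\nabla h_L$ almost everywhere. Apply dominated convergence. ∎

**Proposition 6.** Let $T\subset S^{N-1}$ be nonempty, closed and symmetric. For $0<q\le1$,
$$\mathbb P(E\cap T\ne\emptyset)\le q^{n+1}\,\mathbb E\exp\Big(\frac{1-q^2}2\,h_T(G)^2\Big).$$

*Proof.* Denote the expectation by $\Psi(T)$, and set $\Psi(\emptyset)=0$. For $L=\operatorname{conv}T$ we have $|\nabla h_L|=1$ almost everywhere. Lemma 5 thus gives $\mathbb E\Psi(T\cap G'^\perp)\le q\Psi(T)$.

The subspace $E$ is an intersection of $n$ independent random hyperplanes, so $\mathbb E\Psi(T\cap E)\le q^n\Psi(T)$. If $T\cap E$ is nonempty, it contains a pair $\pm x$, and then $\Psi(T\cap E)\ge1/q$. ∎

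For convex cones, exact information of this kind comes from the conic Crofton and Steiner formulas (see [ALMT]). We will need nonconvex cones.

## 4. The Laplace transform of $H_t$

We use two known inequalities. Let $\mu=e^{-V}dy$ be a probability measure such that $V-q^2|y|^2/2$ is even and convex. For even, locally Lipschitz $f\in L^2(\mu)$, Cordero-Erausquin, Fradelizi and Maurey [CFM] proved
$$\operatorname{Var}_\mu f\le\frac1{2q^2}\int|\nabla f|^2d\mu.\tag{9}$$
For 1-Lipschitz $f$ with mean $\bar f$, one has $\int e^{\lambda(f-\bar f)}d\mu\le e^{\lambda^2/(2q^2)}$ for all real $\lambda$ [L]. Averaging over $\lambda\sim N(0,q^2/2)$ gives
$$\int e^{q^2(f-\bar f)^2/4}d\mu\le\sqrt2.\tag{10}$$

**Lemma 7.** For $0<q\le1$ and $s=1-q^2$,
$$d(t)\log\frac1q-\frac{v(t)}{q^2}\le\log\mathbb Ee^{sH_t(G)/2}\le d(t)\log\frac1q.$$

*Proof.* Write $H=H_t$, and let $\psi(s)$ be the middle term. Let $\mu_s$ be the probability measure with density proportional to $e^{(sH(y)-|y|^2)/2}$. By (4), $|y|^2-H$ is convex, so (9) applies to $\mu_s$. By (6), $|\nabla H|^2\le4H$. Therefore
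$$\psi''(s)=\tfrac14\operatorname{Var}_{\mu_s}H\le\frac1{2(1-s)}\int H\,d\mu_s=\frac{\psi'(s)}{1-s}.$$
Thus $(1-s)\psi'(s)\le\psi'(0)=d(t)/2$. Integration gives the upper bound.

For the lower bound, let $\lambda=1/q-1$ and $\Phi(y)=y+\lambda X_t(y)$. This map is the Lipschitz gradient of a strongly convex function, hence a bi-Lipschitz bijection. Changing variables and applying Jensen's inequality,
$$\psi(s)\ge\mathbb E\log\det(I+\lambda A)+\tfrac12\mathbb E\big[sH(\Phi(G))-|\Phi(G)|^2+|G|^2\big].$$
Since $0\preceq A\preceq I$, the first term is at least $\log(1+\lambda)\,\mathbb E\operatorname{tr}A=d(t)\log(1/q)$.

Test $x=X_t(y)/q$ in the definition of $H(\Phi(y))$ and use (6). This gives
$$H(\Phi(y))\ge\frac{H(y)}{q^2}-\frac{2\lambda}q\,t^2\|X_t(y)\|^2.$$
Also $|\Phi(y)|^2-|y|^2\le(2\lambda+\lambda^2)H(y)=sH(y)/q^2$. So the second term is at least $-s\lambda v(t)/q\ge-v(t)/q^2$. ∎

## 5. The upper bound

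For a seminorm $\phi$ and $t>0$, put
$$a=R_\phi(K\cap tB),\qquad b=t\left(\frac{\mathbb E\phi(X_t(G))^2}{1+v(t)}\right)^{1/2}.\tag{11}$$

**Proposition 8.** If $k=n+1-d(t)\ge1/4$, then for all $u\ge1$,
$$\mathbb P\big(R_\phi(K\cap E)>Cu(a+b)\big)\le u^{-(k+v(t))/3}.$$

*Proof.* Assume $\phi\neq0$. By rescaling $K$ and $\phi$, assume $t=1$ and $a+b=1$. Write $v=v(1)$. Then
$$\phi(x)\le\|x\|+|x|,\qquad\mathbb E\phi(X_1(G))^2\le1+v.\tag{12}$$
Set
$$q=e^{-8}u^{-1/2},\qquad s=1-q^2,\qquad r=1+\frac{40}{q^2},\qquad\eta=\frac{16}{(r-1)^2}=\frac{q^4}{100}.$$
Let $\mathcal C=\{x:\phi(x)\ge r\|x\|\}$ and $T=\mathcal C\cap S^{N-1}$. Since $r\le Cu$, it suffices to bound $\mathbb P(E\cap T\ne\emptyset)$. We may assume that $T$ is nonempty.

*Step 1: a pointwise bound on $h_T$.* Define a body $K'$ by $\|x\|_{K'}^2=5\|x\|^2+\phi(x)^2$. Let $H',X',d',v'$ be its associated objects at scale $1$. Put $Y=X_2(y)$, the proximal point for $K$ at scale $2$. Applying (7) with $t=2$ and $x=X'$ gives
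$$f^2:=H_2-H'\ge|X'-Y|^2+\|X'\|^2+\phi(X')^2.\tag{13}$$
In particular $|\nabla f^2|=2|Y-X'|\le2f$, so the nonnegative function $f$ is 1-Lipschitz.

For $x\in\mathcal C$, use $r\|x\|\le\phi(X')+\phi(x-X')$, then (12) and (13):
$$(r-1)\|x\|\le\phi(X')+\|X'\|+|X'-Y|+|x-Y|\le2\big(f^2+|x-Y|^2\big)^{1/2}.$$
Thus $4\|x\|^2\le\eta(f^2+|x-Y|^2)$. Since $\eta\le1$, another application of (7) with $t=2$ yields
$$h_T(y)^2=\max_{x\in\mathcal C}\big\{2\langle x,y\rangle-|x|^2\big\}\le H_2(y)+\eta f(y)^2.\tag{14}$$

*Step 2: $f$ is small under the tilted measure.* Testing $x=X_1(y)$ in $H'(y)$ gives $d'\ge d(1)-5(1+v)$. By (8) and $\frac12\|\cdot\|_{K'}\ge\|\cdot\|$,
$$\tfrac34v'\le d_{K'}(1/2)-d'\le d(1)-d'.$$
Hence $v'\le7(1+v)$.

Let $\mu$ be the probability measure with density proportional to $e^{(sH_2(y)-|y|^2)/2}$. By both parts of Lemma 7,
$$\int e^{-sf^2/2}d\mu=\frac{\mathbb Ee^{sH'(G)/2}}{\mathbb Ee^{sH_2(G)/2}}\ge q^{\,d(2)-d'}e^{-v'/q^2}\ge e^{-12(1+v)/q^2}.$$
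Let $\bar f=\int f\,d\mu$. Since $s\ge q^2$,
$$-\frac{sf^2}2\le-\frac{q^2f^2}4\le-\frac{q^2\bar f^2}8+\frac{q^2(f-\bar f)^2}4.$$
By (10), the same integral is at most $\sqrt2e^{-q^2\bar f^2/8}$. Comparing the two bounds gives $\bar f^2\le100(1+v)/q^4$. Using (10) again, with $\eta\le q^2/4$,
$$\int e^{\eta f^2/2}d\mu\le e^{\eta\bar f^2}\int e^{\eta(f-\bar f)^2}d\mu\le\sqrt2\,e^{1+v}\le e^{2(1+v)}.\tag{15}$$

*Step 3: conclusion.* By (8), $n+1-d(2)\ge k+3v/4\ge(1+v)/4$. Proposition 6, (14), Lemma 7 and (15) now give
$$\mathbb P(E\cap T\ne\emptyset)\le q^{\,n+1-d(2)}e^{2(1+v)}\le(e^8q)^{k+3v/4}\le u^{-(k+v)/3}.\qquad∎$$

## 6. Linear functionals and mean width

In this section $t>0$ and $u\ge1$ are arbitrary, and
$$v=v(t),\qquad k=n+1-d(t),\qquad\ell=d(t)-n.$$

**Lemma 9.** Let $\theta\in\mathbb R^N$.

(a) If $k\ge1/4$, then $\mathbb P\big(h_{K\cap E}(\theta)>C_1ut|\theta|\big)\le u^{-(k+v)/3}$.

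(b) If $\ell\ge1/4$, then $\mathbb P\big(h_{K\cap E}(\theta)<h_{K\cap tB}(\theta)/(Cu)\big)\le u^{-(\ell+v)/4}$.

*Proof.* For (a), apply Proposition 8 to $\phi=|\langle\theta,\cdot\rangle|$. Clearly $a\le t|\theta|$, and $b\le t|\theta|$ by (5).

For (b), assume $n\ge1$ and $\theta\ne0$, since the other cases are trivial. As in the lower bounds of [HKNPU, GLTV], we correct a fixed vector so that it lands in $E$. Choose $x_0\in K\cap tB$ with $\langle\theta,x_0\rangle=h:=h_{K\cap tB}(\theta)$. Put
$$M=2C_1u,\qquad L=\{x\in K:|\langle\theta,x\rangle|\le h/(2M)\}.$$
Since $L\supset K\cap\theta^\perp$, Lemma 4 and (8) give
$$d_L(t/2)\ge d_K(t/2)-1\ge n-1+\ell+3v/4.$$
The subspace $E^\perp$ is Haar distributed with codimension $N-n$. By (4),
$$(N-n)+1-d_{L^\circ}(2/t)\ge\ell+3v/4.$$
Apply (a) to $L^\circ$, $E^\perp$ and $x_0$ at scale $2/t$. With probability at least $1-u^{-(\ell+v)/4}$,
$$\min_{z\in E}\|x_0-z\|_L=h_{L^\circ\cap E^\perp}(x_0)\le M.$$
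A minimizer $z\in E$ satisfies $\|z\|\le1+M$ and $\langle\theta,z\rangle\ge h/2$. This proves (b). ∎

**Lemma 10.** There is a universal $C_2\ge1$ such that:

(a) If $k\ge1/3$, then $\mathbb P\big(w(K\cap E)>C_2u\,t\sqrt{n+1}\big)\le u^{-(k+v)/4}$.

(b) If $\ell\ge1/3$, then $\mathbb P\big(w(K\cap E)<t\sqrt{n+1}/(C_2u)\big)\le u^{-(\ell+v)/4}$.

*Proof.* Let $\Gamma$ be a standard Gaussian $(n+1)\times N$ matrix, and let $\xi$ be an independent standard Gaussian vector in $\mathbb R^{n+1}$. For $M\ge t$ put
$$\hat K=\{(x,z):\|x\|^2+z^2/M^2\le1\},\qquad\hat E=\{(x,z):\Gamma x=z\xi\}.$$
Then $\hat E$ is Haar distributed with codimension $n+1$ in $\mathbb R^{N+1}$. We have
$$d_{\hat K}(t)=d(t)+\frac{M^2}{M^2+t^2},\qquad v_{\hat K}(t)\ge v,\qquad h_{\hat K\cap tB}(e_{N+1})=t.$$
As $M\to\infty$, $h_{\hat K\cap\hat E}(e_{N+1})$ increases to $Z=\max\{z:z\xi\in\Gamma K\}$. Under the respective hypotheses, Lemma 9 therefore gives
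$$\mathbb P(Z>Cut)\le u^{-(k+v)/4},\qquad\mathbb P\big(Z<t/(Cu)\big)\le u^{-(\ell+v)/4}.$$

Rotating $\xi$ to the last coordinate axis shows that $Z$ has the law of $h_{K\cap E}(G)/|\xi|$, with $E,G,\xi$ independent. The first two moments of a seminorm of a Gaussian vector are equivalent. So, by the Paley–Zygmund and Markov inequalities, each of the events
$$\frac{h_{K\cap E}(G)}{|\xi|}\ge\frac{c\,w(K\cap E)}{\sqrt{n+1}},\qquad\frac{h_{K\cap E}(G)}{|\xi|}\le\frac{C\,w(K\cap E)}{\sqrt{n+1}}$$
has conditional probability at least $c$ given $E$. This proves (a) and (b) with an extra factor $1/c$ in the probabilities. The exponents are at least $1/12$, so enlarging $C_2$ absorbs this factor. ∎

## 7. Proof of Theorem 1

Rescale $K$ so that $t_n=1$, and write $v=v_n$. Then $k=\ell=1/2$, and Lemma 10 proves (3).

**The parameter $v$ is bounded below.** Put $\lambda=(6v)^{-1/2}$. By (8), $d(\lambda)\ge n+1/3$ and $d(1/\lambda)\le n+2/3$. Apply Lemma 10 at these two scales with $u=3^{12}$. With positive probability,
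$$\frac{\lambda}{C_2u}\le\frac{w(K\cap E)}{\sqrt{n+1}}\le\frac{C_2u}\lambda.$$
Hence $\lambda\le3^{12}C_2$, that is, $v\ge c$.

Let $a,b$ be as in (11), and assume $\phi\ne0$. We have
$$b^2=\frac v{1+v}\cdot\frac{\mathbb E\phi(X)^2}{\mathbb E\|X\|^2}.$$
So (1) is equivalent to $R_\phi(K\cap E)\simeq a+b$. Proposition 8 gives the upper bound.

**Lower bound by $a$.** By the Hahn–Banach theorem there is $\theta$ with $\langle\theta,\cdot\rangle\le\phi$ and $h_{K\cap B}(\theta)=a$. By Lemma 9(b), with probability at least $1-u^{-(1+v)/8}$,
$$R_\phi(K\cap E)\ge a/(Cu).\tag{16}$$

**Lower bound by $b$.** Put $\varepsilon=1/(2C_2^2u^2)$ and $r=\varepsilon^2b/5$. Suppose that $r\ge a$. Define $K'$ by
$$\|x\|_{K'}^2=\|x\|^2+\phi(x)^2/r^2.$$
We show that this truncation reduces the mean width of the section. Since $\phi\le r(\|\cdot\|+|\cdot|)$, every $x$ satisfies
$$\phi(X)/r\le\phi(x)/r+\|x\|+\|X\|+|x-X|.$$
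Consequently,
$$\|x\|_{K'}^2+|x-X|^2\ge\frac{\phi(X)^2}{4r^2}-\|X\|^2.$$
The first line of (7) now gives
$$\begin{aligned}2\langle x,G\rangle-|x|^2-\varepsilon^2\|x\|_{K'}^2&\le|X|^2+\Big(2\|x\|\|X\|-\frac{\varepsilon^2}2\|x\|^2\Big)-\frac{\varepsilon^2}2\big(\|x\|_{K'}^2+|x-X|^2\big)\\&\le|X|^2+\frac{3\|X\|^2}{\varepsilon^2}-\frac{\varepsilon^2\phi(X)^2}{8r^2}.\end{aligned}$$
Maximize over $x$ and take expectations. By (6), $\mathbb E|X|^2=n+\frac12-v$, so
$$d_{K'}(\varepsilon)\le n+\tfrac12-v+\frac{3v}{\varepsilon^2}-\frac{25(1+v)}{8\varepsilon^2}\le n+\tfrac12-v.$$
Apply Lemma 10(a) to $K'$ at scale $\varepsilon$, and Lemma 10(b) to $K$ at scale $1$. With probability at least $1-2u^{-(1+v)/8}$,
$$w(K'\cap E)\le\frac{\sqrt{n+1}}{2C_2u}\le\tfrac12\,w(K\cap E).$$
On this event $R_\phi(K\cap E)>r$, since otherwise $K\cap E\subset\sqrt2\,(K'\cap E)$.

Combine this with (16). Whether or not $r\ge a$, with probability at least $1-3u^{-(1+v)/8}$,
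$$R_\phi(K\cap E)\ge\frac{\max(a,r)}{Cu}\ge\frac{a+b}{C'u^5}.$$
Renaming $u$ and adjusting the constants proves (1).

**The Euclidean radius.** Take $\phi=|\cdot|$, and put $Q=(n+\frac12)/v\ge1$. The right side of (1) is
$$\min\{R(K),1\}+\sqrt{Q-1}.$$
Each summand is at most $\sqrt Q$. Each is also at most $R(K)$, because $|X|\le R(K)\|X\|$. The sum is at least $R(K)$ if $R(K)\le1$, and at least $\sqrt Q$ otherwise. Thus it is within a factor 2 of $\min\{R(K),\sqrt Q\}$, which proves (2). ∎

**Remark (duality).** By (4), $t_n(K)\,t_{N-n-1}(K^\circ)=1$. Hence, for Haar subspaces with $\dim E+\dim F=N+1$, formula (3) gives, with probability at least $0.99$,
$$w(K\cap E)\,w(K^\circ\cap F)\asymp\sqrt{\dim E\cdot\dim F}.$$
This holds in every position of $K$.

## 8. Proof of Theorem 2

Normalize $R(K\cap F)=1$. Put $m=n+1$ and $t^2=2(N-j)/(m-j)$. Since $\|x\|\ge|x|$ on $F$, Lemma 4 gives
$$d:=d(t)\le j+\frac{N-j}{1+t^2}.$$
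Hence $k:=m-d\ge(m-j)/2$.

Let $r=ut\sqrt{em/k}$, $\eta=t^2/r^2$ and $T=\{x\in S^{N-1}:\|x\|\le1/r\}$. We may assume that $T$ is nonempty. The ratio formula for $H_t$ gives $h_T^2\le(1+\eta)H_t$. Define $q_0,q\in(0,1)$ by
$$q_0^2=\eta d/k,\qquad(1-q^2)(1+\eta)=1-q_0^2.$$
Then $q^2\le\eta+q_0^2=\eta m/k$. Proposition 6 and Lemma 7 yield
$$\mathbb P\big(R(K\cap E)\ge r\big)\le q^mq_0^{-d}\le\Big(\frac{\eta m}k\Big)^{k/2}\Big(\frac md\Big)^{d/2}\le\Big(\frac{e\eta m}k\Big)^{k/2}=u^{-k}.$$
Since $r\le2\sqrt e\,u\sqrt{m(N-j)}/(m-j)$, the stated inequality follows.

For optimality, take an ellipsoid with $j$ semi-axes equal to $M$ and $N-j$ equal to $1$. Let $F$ be spanned by the latter. For any ellipsoid,
$$\mathbb E\|X_t(G)\|^2=\sum_i\frac{\sigma_i^2}{(\sigma_i^2+t^2)^2}.$$
As $M\to\infty$, we have $(N-j)/(1+t_n^2)\to n+\frac12-j$. Therefore $\mathbb E\|X\|^2\to(n+\frac12-j)^2/(N-j)$, while $R(K)\to\infty$. Formula (2) gives the matching lower bound. ∎

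## 9. Proof of Theorem 3

Let $K=\mathcal E_p$ and $1/p+1/p'=1$. Constants in this section may depend on $p$. We construct a decomposition $G=Y+W$ such that
$$\begin{gathered}\mathbb E\langle G,Y\rangle=n+\tfrac12,\qquad\nu:=\mathbb E\langle Y,W\rangle\asymp S,\\\mathbb E\|Y\|^2\le C\kappa^{-2}S^{2/p},\qquad\mathbb Eh_K(W)^2\le C\kappa^2S^{2/p'}.\end{gathered}\tag{17}$$

**The case $1<p<\infty$.** Take $Y_i=a_iG_i$, so that $\nu=S$. The definition of $a_i$ gives
$$\sum(a_i/\sigma_i)^p=\kappa^{-p}S,\qquad\sum\big((1-a_i)\sigma_i\big)^{p'}=\kappa^{p'}S.$$
Equivalence of Gaussian moments yields (17).

**The cases $p=1,\infty$.** For $\theta>0$, split $g$ into its clipped part $\operatorname{sign}(g)\min(|g|,\theta)$ and the remainder. Put $\pi=\mathbb P(|g|>\theta)$. The covariances of these two parts with $g$ are $1-\pi$ and $\pi$. Their product $U=\theta(|g|-\theta)_+$ satisfies
$$\mathbb EU\asymp\pi(1-\pi),\qquad\mathbb EU^2\le C\,\mathbb EU.$$
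By continuity it suffices to check the two limits. As $\theta\to0$, the two moments are of order $\theta$ and $\theta^2$. As $\theta\to\infty$, they are asymptotic to $\pi$ and $2\pi$.

For $p=1$, let $W_i$ be $G_i$ clipped at $\kappa/\sigma_i$. Then $h_K(W)\le\kappa$ and $\|Y\|=\kappa^{-1}\sum U_i$. For $p=\infty$, let $Y_i$ be $G_i$ clipped at $\sigma_i/\kappa$. Then $\|Y\|\le1/\kappa$ and $h_K(W)=\kappa\sum U_i$. In both cases $\nu=\sum\mathbb EU_i\asymp S$.

The number $S$ is the variance of a sum of independent Bernoulli variables with mean $n+\frac12$, so $S\ge1/4$. Thus $\mathbb E(\sum U_i)^2\le\nu^2+C\nu\le C'S^2$, which proves (17).

**Conclusion.** Put $\tau=\kappa S^{1/2-1/p}$. Test $Y$ in $H_t^K(G)$ and $W$ in $H_{1/t}^{K^\circ}(G)$. By (4) and (17), there is $\Lambda=\Lambda(p)\ge1$ such that, for all $t>0$,
$$\nu\Big(1-\frac{\Lambda t^2}{\tau^2}\Big)\le d(t)-\big(n+\tfrac12\big)\le\nu\Big(\frac{\Lambda\tau^2}{t^2}-1\Big).$$
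Taking $t=t_n$ gives $\tau^2/\Lambda\le t_n^2\le\Lambda\tau^2$. Taking $t=t_n/(2\Lambda)$ then gives $d(t)-d(t_n)\asymp\nu$. By (8), this difference is also of order $v_n$. Hence
$$v_n\asymp S,\qquad\mathbb E\|X\|^2=v_n/t_n^2\asymp\kappa^{-2}S^{2/p},$$
and (2) completes the proof. ∎

### Two cases left open in [GLTV]

**Two axis lengths.** Let $p=2$ and $N=2n$, with $n$ semi-axes equal to $M\ge1$ and $n$ equal to $1$. For $M>\sqrt n$, the bounds in [GLTV] are $c\sqrt n$ and $Cn$. The equation for $\kappa$ is
$$\frac1{1+\kappa^2}=\frac1{2n}+\frac{\kappa^2}{M^2+\kappa^2}.$$
It forces $\kappa^2<M$, and hence $1+\kappa^2\asymp\min(M,n)$. Thus $S/\kappa^2\asymp n/\min(M,n)^2$, and
$$R(\mathcal E_2\cap E)\simeq\min(M,n).$$

**Slow polynomial decay.** Let $1<p<2$, $\sigma_i=i^{-\gamma}$ with $0<\gamma<1/p'$, and $1\le n\le N/2$. Here constants also depend on $\gamma$. Always $a_i\le(\sigma_i/\kappa)^{p'}$. Since $a_N\le3/4$, for $i\ge N/2$ we have $a_i\asymp(\sigma_N/\kappa)^{p'}$ and $1-a_i\asymp1$. Therefore $n\asymp S\asymp N(\sigma_N/\kappa)^{p'}$, and
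$$R(\mathcal E_p\cap E)\simeq\min\big\{1,\ N^{1/p'-\gamma}/\sqrt n\big\}.$$
In [GLTV] this was obtained for $n\lesssim N^{2/p'}$.
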